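\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\G}{\mathbf G}
\newcommand{\bP}{\mathbf P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\hm}{h_{\max}}

\begin{document}
\title{Entropy and escape of mass for arithmetic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the optimal inequality between entropy and escape of mass for every diagonalizable element acting on an arithmetic quotient of a semisimple group. In particular, Kadyrov's bound for Hilbert modular spaces is sharp. We also determine exactly when his conjecture for $\Q$-rank one holds; it is false in general.
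\end{abstract}

\maketitle

\section{Introduction}
Probability measures on a non-compact homogeneous space can lose mass in a weak$^*$ limit. If they are invariant under a diagonal element, high entropy restricts this loss. This was found by M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel and A.~Venkatesh \cite{ELMV} for the modular surface, and S.~Kadyrov \cite{Kad} extended it as follows.

\begin{thm}[Kadyrov]\label{thm:kad}
Let $\mathcal O$ be the ring of integers of a number field, and let $T$ be right translation by a diagonal element on $X=\SL_2(\mathcal O)\backslash\SL_2(\R)^r\times\SL_2(\C)^s$, with maximal entropy $\hm>0$. Any weak$^*$ limit $\mu$ of $T$-invariant probability measures of entropy at least $h$ has $\mu(X)\ge 2h/\hm-1$.
\end{thm}

Kadyrov expected this to be sharp, and he conjectured the same bound for all arithmetic lattices of $\Q$-rank one \cite[Conjecture~1.3]{Kad}. Two other families of spaces have been studied in depth. For groups of \emph{real} rank one, Einsiedler, Kadyrov and Pohl \cite{EKP} proved inequality \eqref{eqn:main} below with $h_\infty=\hm/2$, and Kadyrov and Pohl \cite{KP} showed it to be sharp. On $\SL_d(\Z)\backslash\SL_d(\R)$, elements with two eigenvalues were treated in \cite{EK,KKLM}, with sharpness in \cite{Kad2,Kim}. R.~Mor \cite{Mor1,Mor2} bounded the entropy in the cusp of this space for all positive diagonal elements, and announced that his bounds are tight; see also the related work of Solan \cite{Sol}. For general spaces, Guan and Shi \cite{GS} proved that the points diverging on average do not have full dimension.

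Our goal is the exact answer for all arithmetic quotients. Let $\G$ be a connected semisimple $\Q$-group of $\Q$-rank $\ell\ge1$, let $G=\G(\R)^\circ$, and let $\Gamma\subset G\cap\G(\Q)$ be an arithmetic subgroup. Let $a\in G$ be diagonalizable over $\C$, and put
$$X=\Gamma\backslash G,\qquad T(x)=xa.$$
Fix a minimal parabolic $\Q$-subgroup $\bP_0$ and a maximal $\Q$-split torus in it, with real Lie algebra $\fs$. Let $\fa\supset\fs$ be the Lie algebra of a maximal $\R$-split torus. Order the roots of $\fa$ compatibly with $\bP_0$, let $W$ be their Weyl group, and let $\rho$ be half the sum of the positive roots. Roots are always counted with multiplicity. The hyperbolic part of $a$ is conjugate to $\exp Y$ for a unique dominant $Y\in\fa$. The maximal entropy of $T$ is $\hm=2\rho(Y)$, and Haar measure attains it (see \cite{EL}).

Let $\bP_1,\dots,\bP_\ell$ be the maximal parabolic $\Q$-subgroups containing $\bP_0$, and let $\chi_j\in\fa^*$ be the sum of the roots in the unipotent radical of $\bP_j$. Define
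$$\beta_j=\max\{\rho(y): y\in\conv(WY),\ \chi_j(y)=0\},\qquad\beta=\max_j\beta_j,$$
and
\begin{equation}\label{eqn:hinf}
h_\infty=\tfrac12\hm+\beta .
\end{equation}
For a finite invariant measure $\mu\ne0$ we write $h(\mu)=\mu(X)h_{\mu/\mu(X)}(T)$, and we put $h(0)=0$. Weak$^*$ convergence is tested against $C_c(X)$.

\begin{thm}\label{thm:main}
\textup{(i)} If $T$-invariant probability measures $\mu_n$ on $X$ converge weak$^*$ to $\mu$, then
\begin{equation}\label{eqn:main}
\limsup_{n\to\infty}h(\mu_n)\le h(\mu)+(1-\mu(X))\,h_\infty .
\end{equation}
\textup{(ii)} Every $T$-invariant measure $\mu$ with $\mu(X)\le1$ is the weak$^*$ limit of $T$-invariant probability measures whose entropies converge to the right side of \eqref{eqn:main}.
\end{thm}

Taking $\mu=0$, we see that $h_\infty$ is exactly the entropy in the cusp. By the Margulis arithmeticity theorem, the result covers every irreducible non-uniform lattice in a centre-free semisimple group of real rank at least two without compact factors. In the form of Theorem~\ref{thm:kad} it reads as follows.

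\begin{cor}\label{cor:mass}
Suppose that $h_\infty<\hm$, as is the case when $\G$ is almost $\Q$-simple and $Y\ne0$. For every $\epsilon>0$ there is a compact set $Z\subset X$ such that every $T$-invariant probability measure $\nu$ satisfies
$$\nu(Z)\ge\frac{h(\nu)-h_\infty}{\hm-h_\infty}-\epsilon .$$
Any weak$^*$ limit of such measures with entropies tending to $h$ has mass at least $(h-h_\infty)/(\hm-h_\infty)$. This mass is attained for each $h\in[h_\infty,\hm]$.
\end{cor}

Let $\rho'$ be half the sum of the positive roots that vanish on $\fs$.

\begin{cor}\label{cor:rankone}
If $\G$ has $\Q$-rank one, then $h_\infty=\frac12\hm+\max_{w\in W}\rho'(wY)$. Let $Y\neq0$. Then Kadyrov's conjecture holds for $(X,T)$ if and only if no root vanishing on $\fs$ belongs to a simple factor of $G$ in which $Y$ is non-zero. When it holds, it is sharp.
\end{cor}

For Hilbert modular spaces $\rho'=0$, so Theorem~\ref{thm:kad} is sharp. For a counterexample to the conjecture, let $\G$ be the special orthogonal group of
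$$2x_0x_4+x_1^2+x_2^2-3x_3^2 .$$
The ternary part is anisotropic over $\Q$, so $\G$ has $\Q$-rank one, while $G=\operatorname{SO}(3,2)^\circ$. In the usual coordinates $\fs=\R(1,0)$, $\rho=(\frac32,\frac12)$ and $\rho'=(0,\frac12)$. For $Y=(1,0)$ we get $\hm=3$ and $h_\infty=2>\frac32$.

\begin{cor}\label{cor:sld}
Let $\Gamma=\SL_d(\mathcal O)$. At each archimedean place $v$ let $y_{v,1}\ge\dots\ge y_{v,d}$ be the logarithms of the moduli of the eigenvalues of $a$. Put $\delta_v=1$ if $v$ is real and $\delta_v=2$ if $v$ is complex. Then
$$h_\infty=\hm-\max_{1\le m<d}\ \sum_v\delta_v\,(y_{v,1}+\dots+y_{v,m}).$$
\end{cor}

For $\mathcal O=\Z$ this value is Mor's upper bound. The optimization for one maximal parabolic subgroup, which defines $\beta_j$, also appears for $\SL_d(\Z)$ in \cite{Mor2}. Our upper bound uses a Margulis function, a method that originates in \cite{EMM}, was adapted to general lattices by Eskin and Margulis \cite{EM}, and was applied to entropy in \cite{KKLM}. The main new point is a statement about root systems, Proposition~\ref{prop:weights}. It shows that orbits which move between different parts of the cusp do not carry more entropy than orbits which follow one maximal parabolic subgroup. For the lower bound we use the Weyl symmetry of spherical functions to reduce a volume estimate to rank one, and then join orbit segments as in \cite{Kad2,KP}.

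After the preliminaries in \S\ref{sec:prelim}, we deduce Theorem~\ref{thm:main} from two propositions in \S\ref{sec:main}. The first is proved in \S\S\ref{sec:weights}--\ref{sec:partitions} and the second in \S\ref{sec:measures}. The corollaries are proved in \S\ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}
We write $A\ll B$ for $A\le cB$ with a constant $c$, and $A\asymp B$ if also $B\ll A$.

\subsection{Roots}
Let $G=NAK$ be an Iwasawa decomposition with $A=\exp\fa$, where $N$ corresponds to the positive roots and the Cartan involution is $-1$ on $\fa$. Define $H(g)\in\fa$ by $g\in Ne^{H(g)}K$. We have $\G(\R)=K\bP_0(\R)$. After a conjugation we may assume that $a=e^Ya_0$, where $a_0\in K$ commutes with $Y$. The Killing form and the Cartan involution give a $K$-invariant inner product on the Lie algebra $\mathfrak g$ for which the root spaces are orthogonal.

Put $F(\lambda)=\max_{w\in W}\lambda(wY)$ for $\lambda\in\fa^*$. This function is convex and $W$-invariant. The longest element of the Weyl group of the Levi factor of $\bP_j$ fixes $\chi_j$ and sends $\rho$ to $\chi_j-\rho$. Together with linear programming duality, this gives
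\begin{equation}\label{eqn:beta}
\beta_j=\min_{t\in\R}F(t\chi_j-\rho)=\max\{-\rho(y):y\in\conv(WY),\ \chi_j(y)=0\}.
\end{equation}

We regard $\fs^*$ as a subspace of $\fa^*$ by means of the inner product. Let $\alpha_1,\dots,\alpha_\ell\in\fs^*$ be the simple $\Q$-roots, and let $\fs^+\subset\fs$ be the closed positive chamber. Then $\chi_j\in\fs^*$ is a positive multiple of the $j$th fundamental weight. Also $\rho=\rho_\Q+\rho'$, where $\rho_\Q\in\fs^*$ is half the sum of the positive $\Q$-roots. Every element of the relative Weyl group $W_\Q$ is induced by an element of $W$ preserving $\fs$ \cite[\S21]{Bo2}. After multiplying by reflections in roots that vanish on $\fs$, we may assume that this element fixes $\rho'$. Hence
\begin{equation}\label{eqn:WQ}
\lambda\mapsto F(-\lambda-\rho')\quad\text{is convex and $W_\Q$-invariant on }\fs^*.
\end{equation}

\subsection{Reduction theory}
Let $v_j$ be a rational vector in the exterior algebra of $\mathfrak g$ that represents the Lie algebra of the unipotent radical of $\bP_j$. Let $V_j$ be the $\G$-module generated by $v_j$, with the induced norm scaled so that $\|v_j\|=1$. Then
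$$\|g^{-1}v_j\|=e^{-\chi_j(H(g))}\qquad(g\in G).$$
The module $V_j$ is generated from $v_j$ by the unipotent radical opposite to $\bP_j$. So the line $\R v_j$ is the $\fs$-weight space of weight $\chi_j$, and all other weights have the form $\chi_j-\sum_i n_i\alpha_i$ with $n_i\ge0$ and $n_j\ge1$. The weight spaces are rational and mutually orthogonal.

By \cite[Th\'eor\`eme~13.1]{Bo1}, $\G(\R)$ is covered by $\Gamma\Xi\mathfrak S$, with $\Xi\subset\G(\Q)$ finite and $\mathfrak S$ a Siegel set. Conjugation by $e^{-y}$, $y\in\fs^+$, keeps compact subsets of $\bP_0(\R)$ bounded. Thus there is a compact set $\Omega$ with
\begin{equation}\label{eqn:siegel}
\G(\R)=\Gamma\,\Xi\,\exp(\fs^+)\,\Omega .
\end{equation}

\subsection{Spherical functions}
For $\lambda\in\fa^*$ let $\varphi_\lambda(g)=\int_Ke^{(\lambda+\rho)(H(kg))}\,dk$. We use two results of Harish-Chandra; see \cite[Ch.~3 and \S4.6]{GV}. First, $\varphi_{w\lambda}=\varphi_\lambda$ for $w\in W$. Second, there is $d_0$ such that $\varphi_\lambda(e^y)\ll(1+\|y\|)^{d_0}e^{(\lambda-\rho)(y)}$ for dominant $\lambda$ and $y$. Together they give
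\begin{equation}\label{eqn:HC}
\int_Ke^{\lambda(H(ka^n))}\,dk\ll n^{d_0}e^{n(F(\lambda-\rho)-\rho(Y))}\qquad(n\in\N).
\end{equation}

\subsection{Bowen balls}
Let $B(r)$ be the open $r$-ball about the identity for the left-invariant Riemannian metric on $G$, and let
$$B_n(r)=\bigcap_{i=0}^na^iB(r)a^{-i}.$$
These sets are symmetric, and $B_n(r)B_n(r')\subset B_n(r+r')$. Let $U$ and $Q$ be the connected subgroups corresponding to the negative and the non-negative eigenvalues of $\operatorname{ad}Y$. In their own left-invariant metrics, $u\mapsto aua^{-1}$ is a strict contraction of $U$, and $q\mapsto a^{-1}qa$ does not expand $Q$. Using $U\times Q$ as coordinates near the identity, we find $r_0>0$ such that Haar measure $m$ satisfies
\begin{equation}\label{eqn:bowen}
m(B_n(r))\asymp_re^{-\hm n}\qquad(0<r\le4r_0).
\end{equation}
By a packing argument, for each $r\le r_0$ the set $B_n(2r_0)$ is covered by $O_r(1)$ left translates of $B_n(r)$, uniformly in $n$.

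\section{Main ingredients and the proof of Theorem~\ref{thm:main}}\label{sec:main}
The theorem follows from two propositions, whose proofs we postpone.

\begin{prop}\label{prop:partition}
Let $\epsilon>0$, let $Z\subset X$ be compact, and let $\mu$ be a finite measure on $X$. There is a finite Borel partition $\cP$ of $X$, with $\mu$-null boundaries and exactly one unbounded atom, such that
$$h(\nu)\le h_\nu(T,\cP)+h_\infty\,\nu(X\setminus Z)+2\epsilon$$
for every $T$-invariant probability measure $\nu$.
\end{prop}

\begin{prop}\label{prop:measures}
For each $j$ there are $T$-invariant probability measures $\nu_n\to0$ with $\liminf h(\nu_n)\ge\rho(Y)+\beta_j$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Extend $T$ to the one-point compactification of $X$. There $\mu_n$ converges to the invariant probability measure $\bar\mu=\mu+(1-\mu(X))\delta_\infty$, whose entropy is $h(\mu)$. Choose a compact set $Z$ with $\mu(\partial Z)=0$ and $\mu(X\setminus Z)<\epsilon$. Take $\cP$ from Proposition~\ref{prop:partition} and add $\infty$ to its unbounded atom. The boundaries are then $\bar\mu$-null, so
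$$\limsup_n h_{\mu_n}(T,\cP)\le\inf_k\frac1kH_{\bar\mu}\Big(\bigvee_{i=0}^{k-1}T^{-i}\cP\Big)\le h(\mu).$$
Also $\mu_n(X\setminus Z)\to1-\mu(Z)\le1-\mu(X)+\epsilon$. Apply the proposition to $\nu=\mu_n$, and let first $n\to\infty$ and then $\epsilon\to0$.

(ii) Apply Proposition~\ref{prop:measures} with $\beta_j=\beta$. By (i), $h(\nu_n)\to h_\infty$. Since entropy is affine, the measures $\mu+(1-\mu(X))\nu_n$ have the required properties.
\end{proof}

\section{The choice of weights}\label{sec:weights}
Consider any root system in a Euclidean space $E$, possibly reducible or non-reduced. Let $\cW$ be its Weyl group, $\alpha_j$ its simple roots and $\varpi_j$ its fundamental weights. Let $\varrho$ be half the sum of the positive roots, counted with positive $\cW$-invariant multiplicities. For dominant $\lambda\in E$ put $\supp\lambda=\{j:\langle\lambda,\alpha_j\rangle>0\}$.

\begin{prop}\label{prop:weights}
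Let $\cC\subset E$ be a $\cW$-invariant convex set that meets each of the lines $\varrho+\R\varpi_j$. Then there is a finite set $\Lambda$ of non-zero dominant vectors such that
\begin{enumerate}
\item[(a)] $\varrho-\lambda\in\cC$ for all $\lambda\in\Lambda$;
\item[(b)] every $j$ lies in the support of some $\lambda\in\Lambda$;
\item[(c)] if $\lambda\in\Lambda$ and $j\in\supp\lambda$, then $\lambda-\epsilon\alpha_j\in\conv(\Lambda\cup\{0\})$ for all small $\epsilon>0$.
\end{enumerate}
\end{prop}

\begin{proof}
If the system is reducible, apply the statement to each irreducible component $E_c$ and the set $\{\lambda\in E_c:\lambda+\varrho-\varrho_c\in\cC\}$, where $\varrho_c$ is the component of $\varrho$. The union of the resulting sets works. So assume the system is irreducible.

We will take for $\Lambda$ the non-zero vertices of a polytope
$$D=\{\lambda\text{ dominant}:\langle\lambda,\xi\rangle\le1\text{ for all }\xi\in\Theta\},$$
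where $\Theta$ is a non-empty finite set of non-zero dominant vectors. Then (b) holds because $D$ has interior. Property (c) holds because $\lambda-\epsilon\alpha_j$ is dominant and $\langle\alpha_j,\xi\rangle\ge0$. So only (a) has to be arranged.

Write $\lambda'\prec\lambda$ if $\lambda'\in\conv(\cW\lambda)$; then $\lambda\in\cC$ implies $\lambda'\in\cC$. Recall that $\lambda'\prec\lambda$ if and only if
\begin{equation}\label{eqn:hull}
\max_w\langle w\varpi_k,\lambda'\rangle\le\max_w\langle w\varpi_k,\lambda\rangle\quad\text{for all }k,
\end{equation}
and that for dominant $\lambda$ the right side is $\langle\varpi_k,\lambda\rangle$.

For a set $J$ of indices, let $\pi_J$ be the orthogonal projection onto the span of the $\varpi_j$, $j\in J$, and put $\sigma_J=\varrho-\pi_J\varrho$. Let $w_J$ be the longest element of the group generated by the reflections in the $\alpha_i$, $i\notin J$. The vector $\sigma_J$ is half the sum of the positive roots spanned by these $\alpha_i$. Thus $w_J\sigma_J=-\sigma_J$, while $w_J$ fixes the image of $\pi_J$. We write $\sigma_j,w_j$ when $J=\{j\}$. Let $w_0$ be the longest element of $\cW$, and define $j^*$ by $\varpi_{j^*}=-w_0\varpi_j$. Then
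\begin{equation}\label{eqn:flip}
w_0w_j(\sigma_j+s\varpi_j)=\sigma_{j^*}-s\varpi_{j^*}.
\end{equation}
The $j$th line is $\sigma_j+\R\varpi_j$. By taking a midpoint we conclude that
\begin{equation}\label{eqn:self}
\sigma_j\in\cC\quad\text{whenever }j=j^*.
\end{equation}

\emph{Case 1: $\sigma_j\in\cC$ for all $j$.} Take $\Theta=\{\varpi_i/\langle\varrho,\varpi_i\rangle\}_i$. Then $D$ is defined by the inequalities $\langle\lambda,\alpha_i\rangle\ge0$ and $\langle\varrho-\lambda,\varpi_i\rangle\ge0$. If the second is an equality at $\lambda\in D$, then $\varrho-\lambda$ is a non-negative combination of the $\alpha_k$ with $k\ne i$. Hence $\langle\lambda,\alpha_i\rangle\ge\langle\varrho,\alpha_i\rangle>0$. At a vertex, therefore, exactly one of the two is an equality for each $i$. So every non-zero vertex is $\pi_J\varrho$ for some $J\ne\emptyset$.

Pick $j\in J$. We have $\sigma_j=\sigma_J+\lambda'$ with $\lambda'$ fixed by $w_J$. Both $\sigma_j$ and $w_Jw_j\sigma_j=\sigma_J-\lambda'$ lie in $\cC$, and hence so does their midpoint $\sigma_J$. This is (a).

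By \eqref{eqn:self}, Case~1 applies whenever $w_0=-1$. The remaining types are $D_n$ with $n\ge5$ odd, $A_{d-1}$ with $d\ge3$, and $E_6$. In each of them $\cW$ is transitive on the roots. After rescaling we may assume that all multiplicities are $1$ and that $\|\alpha_j\|^2=2$. We use the numbering and the tables of \cite{Bou}.

\emph{Case 2: type $D_n$, $n=2k+1\ge5$.} Here $j=j^*$ for $j\le n-2$. The dominant conjugate of $\sigma_1$ is $(2k-1,2k-2,\dots,1,0,0)$. That of both $\sigma_{n-1}$ and $\sigma_n$ is $(k,k,\dots,1,1,0)$. Their difference has first entry $k-1\ge1$, last two entries $-1,0$, and all other entries non-negative. It therefore pairs non-negatively with every fundamental weight. So $\sigma_{n-1},\sigma_n\prec\sigma_1$, and we are in Case~1.

In the last two cases we take $\Theta=\{\sum_js_j\alpha_j\}$, so that $\Lambda=\{\varpi_j/s_j\}_j$. We need numbers $s_j>0$ with
\begin{equation}\label{eqn:concave}
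2s_j\ge\sum_{i\text{ adjacent to }j}s_i\qquad\text{and}\qquad\varrho-\varpi_j/s_j\in\cC\qquad\text{for all }j.
\end{equation}

\emph{Case 3: type $A_{d-1}$.} Choose $t$ with $\varrho-t\varpi_1\in\cC$. By \eqref{eqn:flip} this vector is conjugate to $\varrho-(d-t)\varpi_{d-1}$. If $t<1$ then $\varrho-\varpi_1\prec\varrho-t\varpi_1$, and the case $d-t<1$ is symmetric. So we may assume $1\le t\le d-1$. Put
$$s_j=\min\Big\{\frac jt,\ \frac{d-j}{d-t}\Big\}.$$
For integer $t$ these are the exponents of \cite{KKLM}. The function $j\mapsto s_j$ is concave and vanishes at $0$ and $d$, which gives the first part of \eqref{eqn:concave}. For the second part it suffices, by symmetry, to prove $\varrho-\frac tj\varpi_j\prec\varrho-t\varpi_1$ for $j\le t$.

Work in $\R^d$ modulo constants, with $\varrho=(d-1,\dots,1,0)$ and $\varpi_j=e_1+\dots+e_j$. The two vectors have the same total sum. For $k<d$ let $S_k$ be the sum of the first $k$ entries of $\varrho$. The sum of the $k$ largest entries of $\varrho-t\varpi_1$ is at least $S_k-\min(t,k)$. Now take any $k$ entries of $\varrho-\frac tj\varpi_j$, of which $p$ are among the first $j$. Their sum is at most
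$$S_k-pt/j-(j-p)(k-p).$$
This equals $S_k-t$ if $p=j$, and it is at most $S_k-k$ if $p<j$. So \eqref{eqn:hull} holds.

\emph{Case 4: type $E_6$.} The diagram is the chain $1,3,4,5,6$ with $2$ attached to $4$. We have
$$(\langle\varrho,\varpi_j\rangle)_j=(8,11,15,21,15,8),\quad(\|\varpi_j\|^2)_j=(\tfrac43,2,\tfrac{10}3,6,\tfrac{10}3,\tfrac43),\quad\|\varrho\|^2=78.$$
Choose $t$ with $\varrho-t\varpi_1\in\cC$. By \eqref{eqn:flip}, $\varrho-(12-t)\varpi_6\in\cC$. Applying the diagram automorphism if necessary, we may assume $t\le6$.

Apply to $\varrho-t\varpi_1$ the simple reflections numbered $1,3,4,2,5$ in this order, followed by $4,6$ if $t\ge5$. In the basis $(\varpi_j)$ this gives the dominant conjugate
$$\lambda(t)=\begin{cases}(1,\ t-4,\ 1,\ 5-t,\ t-4,\ 5-t),&4\le t\le5,\\(1,\ 1,\ 6-t,\ t-5,\ 6-t,\ t-5),&5\le t\le6.\end{cases}$$
It is affine on each of the two intervals. Its coordinates $\langle\lambda(t),\varpi_k\rangle$ at $t=4,5,6$ are
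$$\tfrac13(17,21,31,42,29,16),\qquad\tfrac13(16,21,29,39,28,14),\qquad(5,7,9,13,9,5).$$
Thus each convex function $t\mapsto\max_w\langle w\varpi_k,\varrho-t\varpi_1\rangle$ is non-increasing on $[4,5]$, and hence on $(-\infty,5]$. By \eqref{eqn:hull} we may assume $5\le t\le6$. On this interval the coordinates above satisfy $\langle\lambda(t),\varpi_k\rangle\ge4\|\varpi_k\|$ for all $k$. So $\cC$ contains the ball of radius $4$ about the origin. Now put
$$s_1=\frac1t,\quad s_6=\frac1{12-t},\quad s_2=\frac2{11},\quad s_4=s_2+\frac{s_1+s_6}2,$$
$$s_3=\frac{s_1+s_4}2,\qquad s_5=\frac{s_6+s_4}2 .$$
We have $s_1,s_6\in[\frac17,\frac15]$ and $\frac12(s_1+s_6)\in[\frac16,\frac6{35}]$. Hence $s_4\in(\frac13,\frac4{11})$ and $s_3,s_5\in(\frac29,\frac27)$.

The first part of \eqref{eqn:concave} is an equality for $j=3,4,5$. For $j=1,6$ it says $3s_j\ge s_4$, and for $j=2$ it says $2s_2\ge s_4$; all three hold. The second part holds for $j=1,6$ by the choice of $t$. It holds for $j=2$ by \eqref{eqn:self}, since $\sigma_2=\varrho-\frac{11}2\varpi_2$. For the other indices we use the ball:
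\begin{align*}
\|\varrho-\varpi_j/s_j\|^2&=\tfrac{21}2+\tfrac{10}3\big(s_j^{-1}-\tfrac92\big)^2<14\qquad(j=3,5),\\
\|\varrho-\varpi_4/s_4\|^2&=\tfrac92+6\big(s_4^{-1}-\tfrac72\big)^2<8 .\qedhere
\end{align*}
\end{proof}

\section{The height function}\label{sec:height}
By \eqref{eqn:beta} and \eqref{eqn:WQ}, Proposition~\ref{prop:weights} applies to the $\Q$-roots, with $\varrho=\rho_\Q$ and $\cC=\{\lambda\in\fs^*:F(-\lambda-\rho')\le\beta\}$. Fix the resulting set $\Lambda$. Property (a) says that
\begin{equation}\label{eqn:good}
F(\lambda-\rho)\le\beta\qquad(\lambda\in\Lambda).
\end{equation}
Write $\lambda=\sum_j\lambda_j\chi_j$, so that $\lambda_j\ge0$. Let $D=\conv(\Lambda\cup\{0\})$. Fix $\epsilon_0>0$ such that $\epsilon_0\le\lambda_j$ and $\lambda-\epsilon_0\alpha_j\in D$ whenever $\lambda\in\Lambda$ and $\lambda_j>0$. Using operator norms, put
$$|g|=\max_{\lambda\in\Lambda}\sum_j\lambda_j\log\max\{\|g\|_{V_j},\|g^{-1}\|_{V_j}\}.$$

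\begin{prop}\label{prop:height}
There is $C>0$ with the following property. For every $\tau\in\N$ there is a continuous proper function $f:X\to[1,\infty)$ such that, for all $x\in X$ and $g\in G$, we have $f(xg)\le e^{|g|}f(x)$ and
$$\int_Kf(xka^\tau)\,dk\le C\tau^{d_0}e^{(\beta-\rho(Y))\tau}f(x)+1 .$$
\end{prop}

\begin{proof}
For $q\in\Gamma\Xi$ and $g\in G$ let
$$b_j(q,g)=-\log\|g^{-1}qv_j\|,\qquad b_\lambda=\sum_j\lambda_jb_j .$$
For a vector $\eta\in\fs^+$, to be chosen below, define
$$\psi(g)=\max\Big\{0,\ \sup_{q\in\Gamma\Xi,\ \lambda\in\Lambda}\big(b_\lambda(q,g)-\lambda(\eta)\big)\Big\},\qquad f(\Gamma g)=e^{\psi(g)}.$$
Replacing $g$ by $gg'$ changes each $b_\lambda(q,g)$, and hence $\psi(g)$, by at most $|g'|$. All implied constants below are independent of $\eta$ and $\tau$.

By \eqref{eqn:siegel} we can write $g=q_0e^y\omega$ with $q_0\in\Gamma\Xi$, $y\in\fs^+$ and $\omega\in\Omega$. Then $b_j(q_0,g)=\chi_j(y)+O(1)$. The vectors $q_0^{-1}qv_j$ lie in $\Xi^{-1}\Gamma\Xi v_j$, and so in a fixed lattice of rational vectors. Each of their non-zero weight components therefore has norm $\gg1$. The description of the weights of $V_j$ now shows that $b_j(q,g)\le\chi_j(y)+O(1)$ for all $q$. More precisely,
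\begin{align}
b_j(q,g)&\le\chi_j(y)-\alpha_j(y)+O(1)&&\text{if }qv_j\notin\R q_0v_j,\label{eqn:off}\\
b_j(q,g')&\le b_j(q_0,g')+O(1)\quad\text{for all }g'&&\text{if }qv_j\in\R q_0v_j.\label{eqn:on}
\end{align}
It follows that
\begin{equation}\label{eqn:psi}
\psi(g)=\max_{\lambda\in D}\lambda(y-\eta)+O(1).
\end{equation}
So $f$ is finite and continuous, and by property (b) it is proper.

Let $g'=gka^\tau$ with $k\in K$, and suppose that $\psi(g')>0$. Choose $q$ and $\lambda$ with $b_\lambda(q,g')-\lambda(\eta)\ge\psi(g')-1$. Then
$$b_\lambda(q,g)-\lambda(\eta)\ge\psi(g)-2|a^\tau|-1 .$$
Suppose that $qv_j\notin\R q_0v_j$ for some $j$ with $\lambda_j>0$. By \eqref{eqn:off}, the left side is at most $\lambda(y-\eta)-\epsilon_0\alpha_j(y)+O(1)$. By \eqref{eqn:psi}, $\psi(g)\ge(\lambda-\epsilon_0\alpha_j)(y-\eta)-O(1)$. Hence
$$\epsilon_0\alpha_j(\eta)\le2|a^\tau|+O(1).$$
We choose $\eta$ so deep in $\fs^+$ that this fails for every $j$. Then \eqref{eqn:on} applies to all $j$ with $\lambda_j>0$, and for every $k\in K$ we obtain
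\begin{equation}\label{eqn:local}
f(\Gamma gka^\tau)\le1+O(1)\sum_{\lambda\in\Lambda}e^{b_\lambda(q_0,gka^\tau)-\lambda(\eta)}.
\end{equation}

Finally, write $g^{-1}q_0=k_0p$ with $k_0\in K$ and $p\in\bP_0(\R)$. Since $p$ preserves each line $\R v_j$,
$$b_\lambda(q_0,gka^\tau)=b_\lambda(q_0,g)+\lambda\big(H(k_0^{-1}ka^\tau)\big).$$
Moreover $b_\lambda(q_0,g)-\lambda(\eta)\le\psi(g)$. Integrating \eqref{eqn:local} over $K$ and using \eqref{eqn:HC} and \eqref{eqn:good} completes the proof.
\end{proof}

\begin{lem}\label{lem:cover}
For every $\epsilon>0$ there are a function $f$ as in Proposition~\ref{prop:height} and a number $M_0$ with the following property. For all $r\le r_0$, $x\in X$ and $n\in\N$, the set
$$\{g\in B(r_0):f(xga^i)>M_0\text{ for }0<i<n\}$$
is a union of $\ll_{\epsilon,r}f(x)e^{(h_\infty+\epsilon)n}$ sets $E$ with $E^{-1}E\subset B_n(r)$.
\end{lem}

\begin{proof}
Let $\tau$ be large and let $f$ be the corresponding function. Choose a maximal family of points $g_i\in B(r_0)$ for which the sets $g_iB_\tau(r_0/2)$ are disjoint. The sets $g_iB_\tau(r_0)$ then cover $B(r_0)$. For $z\in X$ we have, with constants independent of $\tau$,
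$$\sum_if(zg_ia^\tau)\ll e^{\hm\tau}\int_{B(2r_0)}f(zga^\tau)\,dg\ll e^{\hm\tau}\int_Kf(zka^\tau)\,dk .$$
The first step uses \eqref{eqn:bowen}. For the second, write $g=kp$ with $p$ in a bounded subset of $AN$, and note that $a^{-\tau}pa^\tau$ stays bounded. By Proposition~\ref{prop:height} we can fix first $\tau$ and then $M_1$ so that
\begin{equation}\label{eqn:step}
\sum_if(zg_ia^\tau)\le e^{(h_\infty+\epsilon)\tau}f(z)\qquad\text{whenever }f(z)\ge M_1.
\end{equation}
For arbitrary $z$ the sum is $\ll_\epsilon f(z)$.

Let $k=\lceil n/\tau\rceil$. Given $g\in B(r_0)$, choose $i_1$ with $g\in g_{i_1}B_\tau(r_0)$. Then $ga^\tau=g_{i_1}a^\tau g'$ with $g'\in B(r_0)$, and we repeat the choice for $g'$. This assigns to $g$ a word $(i_1,\dots,i_k)$ such that
$$ga^{(l-1)\tau+t}\in g_{i_1}a^\tau\cdots g_{i_{l-1}}a^\tau g_{i_l}a^tB(r_0)\qquad(1\le l\le k,\ 0\le t\le\tau).$$
Two elements $g,\tilde g$ with the same word satisfy $g^{-1}\tilde g\in B_n(2r_0)$.

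Put $x_{i_1\dots i_l}=xg_{i_1}a^\tau\cdots g_{i_l}a^\tau$. If $M_0$ is large, the word of any $g$ in our set satisfies $f(x_{i_1\dots i_l})\ge M_1$ for $0<l<k$. Since $f\ge1$, the number of such words is at most the sum of $f(x_{i_1\dots i_k})$ over them. Applying \eqref{eqn:step} $k-1$ times, we see that this sum is $\ll_\epsilon f(x)e^{(h_\infty+\epsilon)n}$. It remains to cover each class by $O_r(1)$ left translates of $B_n(r/2)$.
\end{proof}

\section{Partitions}\label{sec:partitions}
For a partition $\cP$ we write $\cP^n=\bigvee_{i=0}^nT^{-i}\cP$. The next lemma goes back to Katok \cite{Kat}; see also \cite{ELMV,Kad}.

\begin{lem}\label{lem:katok}
Let $\nu$ be an ergodic probability measure and let $r\le r_0$. Suppose that, for all large $n$, a set $Z_n$ with $\nu(Z_n)\ge c>0$ is covered by $m_n$ sets of the form $xB_n(r)$. Then $h(\nu)\le\liminf\frac1n\log m_n$.
\end{lem}

\begin{proof}
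It suffices to bound $h_\nu(T,\mathcal R)$ for finite partitions $\mathcal R$ with $\nu$-null boundaries. Given $\delta>0$, choose $r'\le r$ so small that
$$V=\{z:zB(2r')\text{ is not contained in one atom of }\mathcal R\}$$
has $\nu(V)<\delta$. Call $z$ good if it visits $V$ at most $\delta n$ times up to time $n$, and its atom in $\mathcal R^n$ has measure at most $e^{-n(h_\nu(T,\mathcal R)-\delta)}$. By the ergodic theorem and the Shannon--McMillan--Breiman theorem, the good points of $Z_n$ have measure at least $c/2$ for large $n$. They are covered by $\ll m_n$ sets $zB_n(2r')$ with $z$ good, and each such set meets at most $|\mathcal R|^{\delta n}$ atoms of $\mathcal R^n$. Hence $1\ll m_n|\mathcal R|^{\delta n}e^{-n(h_\nu(T,\mathcal R)-\delta)}$. Let $n\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:partition}]
We follow the approach of \cite{EKP}, using two heights. Take $f$ and $M_0$ from Lemma~\ref{lem:cover}, and choose the following in order.
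\begin{itemize}
\item A number $M\ge M_0$ with $Z\subset\{f\le M\}$ and $\mu(\{f=M\})=0$.
\item A radius $r\le r_0$ such that $g\mapsto xg$ is injective on $B(r)$ when $f(x)\le M$. Let $C_1\ge1$ be the constant in Lemma~\ref{lem:cover} for this $r$.
\item An integer $L\ge2$ with $C_1Me^{h_\infty+\epsilon}\le e^{\epsilon L}$.
\item A number $M'$ such that $f(T^ix)\le M'$ when $f(x)\le M$ and $|i|\le L$.
\item A radius $r'\le r$ such that $g\mapsto xg$ is injective on $B(r')\cup a^{-1}B(r')a$ when $f(x)\le M'$.
\end{itemize}
Let $\cP$ be a finite partition with $\mu$-null boundaries that refines $\{\{f\le M\},\{f>M\}\}$. We require that it has one unbounded atom, contained in $\{f>M'\}$, and that any two points $x,x'$ of any other atom satisfy $x'\in xB(r')$. We will show that
\begin{equation}\label{eqn:tail}
h(\nu)\le h_\nu(T,\cP)+(h_\infty+\epsilon)\,\nu(\{f>M\})+\epsilon,
\end{equation}
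which implies the proposition. By the ergodic decomposition we may assume that $\nu$ is ergodic. Fix $x_0$ such that $O=x_0B(r'/2)$ has positive measure.

Let $n\ge L$ and let $P$ be an atom of $\cP^n$. The set of times $i\in[0,n]$ with $f(T^ix)>M$ is the same for all $x\in P$; denote its size by $n_P$. An \emph{excursion} is a maximal interval of such times that has at least $L$ elements. At every time outside the excursions we have $f\le M'$.

We subdivide the set $\{g\in B(r'/2):x_0g\in P\}$ as time increases. At time $i$ each piece $E$ is to satisfy
\begin{equation}\label{eqn:piece}
E^{-1}E\subset B_i(r),\quad\text{and}\quad a^{-i}E^{-1}Ea^i\subset B(r')\text{ if $i$ is in no excursion.}
\end{equation}
This holds at time $0$ with a single piece.

Suppose that $i$ and $i+1$ are in no excursion, and let $g,\tilde g\in E$. The displacement $a^{-i-1}g^{-1}\tilde ga^{i+1}$ lies in $a^{-1}B(r')a$. It takes $x_0ga^{i+1}$ to $x_0\tilde ga^{i+1}$, and these two points lie in the same bounded atom of $\cP$. By the choice of $r'$, the displacement lies in $B(r')$. So \eqref{eqn:piece} holds at time $i+1$ without subdivision.

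Now consider an excursion with $l$ elements. Let $i$ be the time just before it, or $0$ if there is none. Let $i'$ be the time just after it, or $n$ if there is none. Fix $g_0\in E$, and apply Lemma~\ref{lem:cover} to the point $x=x_0g_0a^i$, the time $i'-i$ and the elements of $a^{-i}g_0^{-1}Ea^i$. This splits $E$ into at most $C_1f(x)e^{(h_\infty+\epsilon)(l+1)}$ pieces $E'$ with $E'^{-1}E'\subset B_{i'}(r)$. If $i'$ is not in the excursion, then $f\le M$ at time $i'$, and the choice of $r$ gives the second part of \eqref{eqn:piece} as before. Here $f(x)\le M$ unless $i=0$, in which case $f(x)\le\sup_Of$.

There are at most $(n+1)/L$ excursions. Therefore $O\cap P$ is covered by
$$\ll_O e^{\epsilon n+(h_\infty+\epsilon)n_P}$$
sets of the form $xB_n(r)$. Let $\delta>0$, and let $Z_n$ be the set of points of $O$ whose atom $P\in\cP^n$ satisfies
$$\nu(P)\ge e^{-n(h_\nu(T,\cP)+\delta)}\qquad\text{and}\qquad n_P\le n\big(\nu(\{f>M\})+\delta\big).$$
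Then $\nu(Z_n)\to\nu(O)$, and $Z_n$ meets at most $e^{n(h_\nu(T,\cP)+\delta)}$ atoms. Applying Lemma~\ref{lem:katok} and letting $\delta\to0$ gives \eqref{eqn:tail}.
\end{proof}

\section{Measures with escape of mass}\label{sec:measures}
Fix $j$, and write $\chi=\chi_j$ and $v=v_j$. Until the last paragraph of this section we assume that $\G$ is almost $\Q$-simple and that $Y\ne0$. Then $G$ has no compact factors and $\Gamma$ is irreducible. By Moore's theorem, $T$ is mixing for Haar measure.

\subsection{Counting excursions}
\begin{lem}\label{lem:volume}
There is $C>0$ such that, for all $L\in\N$, the set
$$S_L=\{k\in K:|\chi(H(ka^L))|\le C\}$$
has Haar measure $\gg e^{L(\beta_j-\rho(Y))}$.
\end{lem}

\begin{proof}
Let $\theta_L$ be the distribution on $\fa$ of $H(ka^L)=H(ke^{LY})$, for $k$ uniform in $K$. The last maximum in \eqref{eqn:beta} is attained at a vertex of the polytope $\conv(WY)\cap\ker\chi$. Such a vertex lies on an edge of $\conv(WY)$. So it suffices to find $C'$ such that, for every point $y$ on an edge,
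\begin{equation}\label{eqn:edge}
\theta_L(\{y':\|y'-Ly\|\le C'\})\gg e^{-L\rho(Y+y)}.
\end{equation}

The Laplace transform of the measure $e^\rho\theta_L$ is $\lambda\mapsto\varphi_\lambda(e^{LY})$, so this measure is $W$-invariant. Hence \eqref{eqn:edge} for $y$ implies \eqref{eqn:edge} for $wy$. The face of $\conv(WY)$ on which a dominant functional is maximal is the convex hull of the orbit of $Y$ under a group generated by simple reflections. Thus every edge is conjugate to $[Y,s_\alpha Y]$ for a simple root $\alpha$ of $\fa$. We may therefore assume that $y=Y-2z$, where $z$ is a multiple of the coroot of $\alpha$ and $0\le\alpha(z)\le\alpha(Y)$.

Write the group opposite to $N$ as $\bar N=\bar N_\alpha\bar N^\alpha$. The first factor corresponds to the roots $-\alpha,-2\alpha$, and the second to the other negative roots. Fix compact sets $\Omega_0\subset\bar N_\alpha\setminus\{1\}$ and $\Omega_1\subset\bar N^\alpha$ of positive measure, and consider the elements
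$$\bar u=e^{L(Y-z)}u_0e^{-L(Y-z)}\cdot e^{LY}u_1e^{-LY},\qquad u_0\in\Omega_0,\ u_1\in\Omega_1.$$
They lie in a bounded set independent of $L$, because $Y$ is dominant and $\alpha(Y-z)\ge0$. The sum of the roots of $\bar N^\alpha$ is invariant under $s_\alpha$, so it vanishes on $z$. These elements therefore form a set of measure $\asymp e^{-2L\rho(Y-z)}=e^{-L\rho(Y+y)}$.

Let $N_\alpha\subset N$ correspond to $\alpha,2\alpha$. The Bruhat decomposition in rank one gives $u_0=u\,c\,\dot s_\alpha u'$. Here $u,u'\in N_\alpha$, the element $c$ centralizes $\fa$, the element $\dot s_\alpha$ represents $s_\alpha$, and all factors are bounded for $u_0\in\Omega_0$. Since $s_\alpha z=-z$,
$$\bar ue^{LY}=e^{L(Y-z)}u_0e^{Lz}u_1\in Ne^{L(Y-2z)}\cdot c\,\dot s_\alpha\,(e^{-Lz}u'e^{Lz})\,u_1 .$$
The product after the dot is bounded, as $\alpha(z)\ge0$. Hence $H(\bar ue^{LY})=Ly+O(1)$.

If $k$ is the $K$-component of $\bar u$, then $H(ke^{LY})=H(\bar ue^{LY})-H(\bar u)=Ly+O(1)$. The function $k\mapsto H(ke^{LY})$ is defined on $Z_K(\fa)\backslash K$. The map $\bar u\mapsto Z_K(\fa)k$ is a diffeomorphism onto an open subset of this space, so it distorts measure by a bounded factor on bounded sets. This proves \eqref{eqn:edge}.
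\end{proof}

Let $X_s=\{\Gamma g:\|g^{-1}v\|\le e^{C-s}\}$. The orbit $\Gamma v$ lies in a lattice and does not contain $0$. So any given compact subset of $X$ is disjoint from $X_s$ for large $s$.

\begin{lem}\label{lem:segments}
For each $s$ there is a compact set $Z\subset X$ with the following property. For every $L\in\N$ there is a finite set $I_L\subset Z\cap T^{-L}Z$ such that
\begin{enumerate}
\item[(a)] $T^ix\in X_s$ for $x\in I_L$ and $0\le i\le L$;
\item[(b)] $x'\notin xB_L(3r_0)$ for distinct $x,x'\in I_L$;
\item[(c)] $|I_L|\gg_se^{L(\rho(Y)+\beta_j)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P^1=\{p\in G:pv=\pm v\}$. Since $\bP_j$ is maximal, the identity component of the stabilizer of $v$ has no non-trivial $\Q$-characters. By the Borel--Harish-Chandra theorem, $\Gamma_1=\Gamma\cap P^1$ is a lattice in $P^1$. Normalize its covolume to be $1$. Choose a compact set $\omega\subset P^1$ whose image in $\Gamma_1\backslash P^1$ has measure at least $\frac34$.

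Let $\zeta\in\fs$ be orthogonal to $\ker\chi$, with $\chi(\zeta)=1$. Every $g\in G$ can be written as $pe^{t\zeta}k$ with $p\in P^1$, $k\in K$ and $t=\chi(H(g))$. In these coordinates Haar measure is $e^{-t}\,dp\,dt\,dk$. Put
$$\Omega_s=\omega\exp([s-C,s+1+C]\,\zeta)K,\qquad E_L=\{g\in\Omega_s:ga^L\in\Gamma_1\Omega_s\},$$
and let $Z$ be the image of $\Omega_s$ in $X$.

For $t\in[s,s+1]$ and $k\in S_L$ we have $e^{t\zeta}ka^L=p'e^{t'\zeta}k'$ with $p'\in P^1$, $k'\in K$ and $|t'-t|\le C$. Right translation by $p'$ preserves the measure on $\Gamma_1\backslash P^1$. So the points $p\in\omega$ with $pp'\in\Gamma_1\omega$ form a set of measure at least $\frac12$, and for these $p$ we have $pe^{t\zeta}k\in E_L$. By Lemma~\ref{lem:volume},
$$m(E_L)\gg_se^{L(\beta_j-\rho(Y))}.$$
The projection $\Omega_s\to X$ has fibres of bounded size, so the same bound holds for the image of $E_L$. Let $I_L$ be a maximal subset of this image satisfying (b). The sets $xB_L(3r_0)$, $x\in I_L$, cover the image, and (c) follows from \eqref{eqn:bowen}.

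For $g\in E_L$ the function $t\mapsto\|e^{-tY}g^{-1}v\|^2$ is a sum of exponentials with non-negative coefficients, so it is convex. It is at most $e^{2(C-s)}$ at $t=0$ and at $t=L$. This gives (a).
\end{proof}

\subsection{Joining excursions}
The following is a version of the shadowing argument of \cite{Kad2,KP}.

\begin{lem}\label{lem:join}
For each compact set $Z\subset X$ there is $L_0\in\N$ with the following property. For every $L\in\N$ and every sequence $x_0,x_1,\dots$ in $Z\cap T^{-L}Z$, there is $z\in X$ with $T^{k(L+L_0)}z\in x_kB_L(r_0)$ for all $k\ge0$.
\end{lem}

\begin{proof}
Let $Z'=Z\overline{B(r_0)}$, and let $\delta>0$ be small. By mixing and compactness there is $L_0$ such that $xB(\delta)a^{L_0}$ meets $x'B(\delta)$ for all $x,x'\in Z'$. Thus $xuqa^{L_0}\in x'B(\delta)$ with $u\in U$ and $q\in Q$ of size $O(\delta)$. It follows that $xua^{L_0}=x'q'u'$ with $q'\in Q$ and $u'\in U$ of size $O(\delta)$. Replacing $u$ by $ua^{L_0}u'^{-1}a^{-L_0}$, we get
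\begin{equation}\label{eqn:connect}
xua^{L_0}=x'q'\qquad\text{with $u\in U$ and $q'\in Q$ of size }O(\delta).
\end{equation}

Put $q_0=1$. Given $q_k\in Q$ of size $O(\delta)$, the point $x_kq_ka^L$ lies in $Z'$. So \eqref{eqn:connect} gives $u_k$ and $q_{k+1}$ with $x_kq_ka^Lu_ka^{L_0}=x_{k+1}q_{k+1}$. Let $L'=L+L_0$. The product
$$w_k=u_k\,(a^{L'}u_{k+1}a^{-L'})\,(a^{2L'}u_{k+2}a^{-2L'})\cdots$$
converges in $U$ and has size $O(\delta)$. The points $z_k=x_kq_k\,a^Lw_ka^{-L}$ satisfy $T^{L'}z_k=z_{k+1}$. For small $\delta$ we have $z_k\in x_kB_L(r_0)$, and we take $z=z_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:measures}]
Let $Z_0\subset X$ be compact, and choose $s$ so large that $Z_0$ is disjoint from $X_s\overline{B(r_0)}$. Take $Z$ and $I_L$ from Lemma~\ref{lem:segments}, take $L_0$ from Lemma~\ref{lem:join}, and put $L'=L+L_0$. Define
$$\Sigma_0=\{z:T^{kL'}z\in I_L\overline{B_L(r_0)}\text{ for all }k\ge0\},\qquad\Sigma=\bigcup_{i=0}^{L'-1}T^i\Sigma_0 .$$
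The set $\Sigma$ is compact and $T\Sigma\subset\Sigma$. By Lemma~\ref{lem:segments}(a), every orbit in $\Sigma$ visits $Z_0$ with upper frequency at most $L_0/L'$. So every invariant probability measure on $\Sigma$ gives $Z_0$ mass at most $L_0/L'$.

Choose $r\le r_0$ such that $g\mapsto xg$ is injective on $B(r)\cup a^{-1}B(r)a$ for all $x\in\Sigma$. Let $z,z'\in\Sigma_0$ be the points given by Lemma~\ref{lem:join} for two sequences in $I_L$ with $x_k\ne x_k'$. Suppose that $T^iz'\in(T^iz)B(r)$ for all $i\in[kL',kL'+L]$. By injectivity, $T^{kL'}z'\in(T^{kL'}z)B_L(r)$. Hence $x_k'\in x_kB_L(3r_0)$, which contradicts Lemma~\ref{lem:segments}(b).

Thus $\Sigma$ contains $|I_L|^k$ points that are $(kL',r)$-separated, for every $k$. The topological entropy of $T|_\Sigma$ is therefore at least $(\log|I_L|)/L'$. By the variational principle there are invariant probability measures $\nu^{(L)}$ with
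$$\liminf_{L\to\infty}h(\nu^{(L)})\ge\rho(Y)+\beta_j\qquad\text{and}\qquad\nu^{(L)}(Z_0)\to0.$$
Letting $Z_0$ exhaust $X$ proves the proposition under our standing assumption.

If $Y=0$, then $\rho(Y)+\beta_j=0$, and we take invariant measures on the compact orbit closures of points tending to infinity. In general, write $\G=\G_1\G_2$ as an almost direct product, where $\G_1$ is the almost $\Q$-simple factor containing the unipotent radical of $\bP_j$. Decompose $a=a_1a_2$ and $Y=Y_1+Y_2$ accordingly. The corresponding arithmetic quotients give a proper, finite-to-one, equivariant map $X_1\times X_2\to X$, and such a map preserves entropy. Push forward the products of the measures constructed on $X_1$ with Haar measure on $X_2$. This adds $2\rho(Y_2)$ to the entropy. On passing from $\G_1$ to $\G$, each of $\rho(Y)$ and $\beta_j$ increases by $\rho(Y_2)$, so the proof is complete.
\end{proof}

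\section{Proofs of the corollaries}\label{sec:cor}
\begin{proof}[Proof of Corollary~\ref{cor:mass}]
The only maximum point of $\rho$ on $\conv(WY)$ is $Y$. If $\G$ is almost $\Q$-simple, then $\chi_j$ is dominant and non-zero on every simple factor of $G$. So $\chi_j(Y)>0$ for $Y\ne0$, and $h_\infty<\hm$.

The bound for limits follows from \eqref{eqn:main} and $h(\mu)\le\mu(X)\hm$. It is attained by Theorem~\ref{thm:main}(ii), applied to multiples of Haar measure. Suppose that the uniform inequality fails for some $\epsilon$, with measures $\nu_n$ and an exhausting sequence of compact sets $Z_n$. Pass to a subsequence along which $\nu_n\to\mu$ and $h(\nu_n)$ converges. Since $\mu(X)\le\liminf\nu_n(Z_n)$, this contradicts the bound for limits.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rankone}]
Here $W_\Q=\{\pm1\}$, so the convex function in \eqref{eqn:WQ} is even. By \eqref{eqn:beta}, $\beta=F(-\rho')$. This equals $F(\rho')$, because $\rho'$ and $-\rho'$ are conjugate under $W$.

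The orbit $WY$ has mean zero, so $F(\rho')=0$ if and only if $\rho'$ vanishes on its span. That span is the part of $\fa$ in the simple factors where $Y\ne0$. Thus $h_\infty=\hm/2$ is equivalent to the stated condition on roots. In that case Corollary~\ref{cor:mass} gives the conjectured bound and its sharpness. Otherwise, Theorem~\ref{thm:main}(ii) with $\mu=0$ contradicts the conjecture.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sld}]
Here $\rho'=0$ and the $\Q$-roots have type $A_{d-1}$. Identify $\fs^*$ with $\R^d$ modulo constants, so that $\rho=(d-1,\dots,0)$ and dominant $\lambda$ satisfy $F(\lambda)=\sum_v\delta_v\sum_i\lambda_iy_{v,i}$. The argument in Case~3 of Proposition~\ref{prop:weights} shows that a $W_\Q$-invariant convex set which meets the first line meets all of them. It also contains some $\rho-t\varpi_1$ with $1\le t\le d-1$. Applying this to the sublevel sets of $F$, we get
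$$\beta=\beta_1=\min_{1\le t\le d-1}F(\rho-t\varpi_1).$$
For an integer $m$ and $t=m+\theta$ with $0\le\theta\le1$, the dominant conjugate of $\rho-t\varpi_1$ is $\rho-(1-\theta)\varpi_m-\theta\varpi_{m+1}$. So the minimum is attained at an integer $m$, where the value is $\rho(Y)-\sum_v\delta_v(y_{v,1}+\dots+y_{v,m})$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bo1} A.~Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.
\bibitem{Bo2} A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.
\bibitem{Bou} N.~Bourbaki, \emph{Lie groups and Lie algebras, Chapters 4--6}, Springer, 2002.
\bibitem{EK} M.~Einsiedler and S.~Kadyrov, \emph{Entropy and escape of mass for $\SL_3(\Z)\backslash\SL_3(\R)$}, Israel J. Math. 190 (2012), 253--288.
\bibitem{EKP} M.~Einsiedler, S.~Kadyrov and A.~Pohl, \emph{Escape of mass and entropy for diagonal flows in real rank one situations}, Israel J. Math. 210 (2015), 245--295.
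\bibitem{EL} M.~Einsiedler and E.~Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, Clay Math. Proc. 10 (2010), 155--241.
\bibitem{ELMV} M.~Einsiedler, E.~Lindenstrauss, Ph.~Michel and A.~Venkatesh, \emph{The distribution of closed geodesics on the modular surface, and Duke's theorem}, Enseign. Math. 58 (2012), 249--313.
\bibitem{EM} A.~Eskin and G.~Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in: Random walks and geometry, de Gruyter, 2004, 431--444.
\bibitem{EMM} A.~Eskin, G.~Margulis and S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998), 93--141.
\bibitem{GV} R.~Gangolli and V.~S.~Varadarajan, \emph{Harmonic analysis of spherical functions on real reductive groups}, Springer, 1988.
\bibitem{GS} L.~Guan and R.~Shi, \emph{Hausdorff dimension of divergent trajectories on homogeneous spaces}, Compos. Math. 156 (2020); arXiv:1805.07444.
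\bibitem{Kad} S.~Kadyrov, \emph{Entropy and escape of mass for Hilbert modular spaces}, J. Lie Theory 22 (2012), 701--722; arXiv:1101.4658.
\bibitem{Kad2} S.~Kadyrov, \emph{Positive entropy invariant measures on the space of lattices with escape of mass}, Ergodic Theory Dynam. Systems 32 (2012), 141--157.
\bibitem{KKLM} S.~Kadyrov, D.~Kleinbock, E.~Lindenstrauss and G.~Margulis, \emph{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. 133 (2017), 253--277.
\bibitem{KP} S.~Kadyrov and A.~Pohl, \emph{Amount of failure of upper-semicontinuity of entropy in non-compact rank-one situations, and Hausdorff dimension}, Ergodic Theory Dynam. Systems 37 (2017), 539--563.
\bibitem{Kat} A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980), 137--173.
\bibitem{Kim} T.~Kim, \emph{High entropy measures on the space of lattices with escape of mass}, arXiv:2403.16840.
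\bibitem{Mor1} R.~Mor, \emph{Bounding entropy for one-parameter diagonal flows on $\SL_d(\R)/\SL_d(\Z)$ using linear functionals}, J. Eur. Math. Soc. (2025); arXiv:2302.07122.
\bibitem{Mor2} R.~Mor, \emph{Upper bounds for the entropy in the cusp for one-parameter diagonal flows on $\SL_d(\R)/\SL_d(\Z)$}, arXiv:2309.01665.
\bibitem{Sol} O.~N.~Solan, \emph{Parametric geometry of numbers with general flow}, arXiv:2106.01707.
\end{thebibliography}
\end{document}
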